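\documentclass[a4paper,11pt]{amsproc}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{openproblem}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}
\newcommand{\R}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\Mat}{\mathrm M}
\newcommand{\Tr}{\operatorname{Tr}}
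\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{Free group factors are not isolated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Alekseev and Thom showed that the hyperfinite $\mathrm{II}_1$-factor is isolated with respect to approximate $*$-isomorphisms in the trace norm. We prove that this fails for free group factors, even when the error is arbitrarily small. There is an explicit separable $\mathrm{II}_1$-factor which is $\delta$-$*$-isomorphic to $L(\bbF_2)$ for every $\delta>0$, but embeds into no free group factor. The main ingredient is a non-linear deformation of operator-valued circular systems along the modular flow of an auxiliary von Neumann algebra.

As applications, free group factors are not Ulam stable, their ultrapowers have non-liftable automorphisms in ZFC, and they have the same ultrapowers as certain factors of $1$-bounded entropy zero.
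\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic question about a metric structure is whether it can be recovered from an approximate copy. For a tracial von Neumann algebra, the structure in question is the operator-norm unit ball with its algebraic operations and the trace norm. An approximate copy is given by an almost surjective map between unit balls which respects the operations up to a uniformly small error, see Definition~\ref{def:approx}. No linearity is assumed.

Alekseev and Thom \cite{AT} proved that the hyperfinite II$_1$-factor $\R$ is Ulam stable in this setting, and deduced that it is isolated: a II$_1$-factor which is a good enough approximate copy of $\R$ is isomorphic to $\R$. They asked whether stability extends to non-injective factors, in particular to free group factors, and whether non-trivial approximate $*$-homomorphisms have any natural source \cite[Section~6]{AT}. Since a factor is close to its large corners, the most one could hope for in general is that close factors are stably isomorphic.

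Our main result (Theorem~A resp.\ Theorem~\ref{thm:main}) shows that this is false. For every $r\in(1,\infty]$ there is a separable II$_1$-factor $M$ which is $\delta$-$*$-isomorphic to $L(\bbF_r)$ for \emph{every} $\delta>0$, although no corner of $M$ embeds into a free group factor. For $r=3$, the factor $M$ is a free Bogoljubov crossed product by $\bigoplus_{\bbN}\bbZ/2$, whose spectral measure is an explicit product measure.

The technical result behind it (Theorem~B resp.\ Theorem~\ref{thm:deformation}) is a general construction. Let $B$ be a tracial von Neumann algebra contained in a von Neumann algebra $\cN$, typically of type III. Twisting the $B$-bimodule $L^2(\cN)$ by the modular flow gives bimodules $H_t$, and these generate tracial von Neumann algebras $M_t$. We show that $M_s$ and $M_t$ are $C|t-s|^{1/2}$-$*$-isomorphic for a universal constant $C$. On the other hand, the isomorphism class of $H_t$ can be very discontinuous in $t$. In our example $H_t$ is the coarse bimodule for a sequence of parameters tending to $0$, while $H_0$ is disjoint from the coarse bimodule.

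It follows that free group factors are not Ulam stable, and Theorem~B supplies the source of examples asked for in \cite{AT}. There are also consequences for ultrapowers. Non-isomorphic separable II$_1$-factors with isomorphic ultrapowers were known to exist by a model-theoretic argument of Farah, Hart and Sherman \cite{FHS}. There the isomorphism comes from the continuum hypothesis or from a suitable ultrafilter on a large set. We obtain $M^{\cU}\cong L(\bbF_r)^{\cU}$ for every non-principal ultrafilter on $\bbN$, in ZFC and by a coordinatewise map. This gives a factor whose $1$-bounded entropy satisfies $h(M)=0$ and $h(M^{\cU})=\infty$, which answers Problem~40 of \cite{KE}. We also find automorphisms of $L(\bbF_r)^{\cU}$ that do not lift to sequences of automorphisms; under the continuum hypothesis these can be had by counting, see \cite{GJ}. Finally, one approximate isomorphism class can contain continuum many stable isomorphism classes.

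\medskip

Related perturbation problems behave differently. Subfactors of a common II$_1$-factor which are close in the trace norm can be compared through conditional expectations, and are governed by the results of Christensen \cite{Chr} and of Popa, Sinclair and Smith \cite{PSS}. In the operator norm, close von Neumann algebras on a Hilbert space are conjugate according to the preprint \cite{OAIKK}. Operator-norm Ulam stability with von Neumann algebra targets was studied in \cite{AFT}, and Roydor \cite{Roy} showed that it characterizes nuclearity. For rigidity of tracial reduced products of matrix algebras see \cite{DBT}. According to the preprint \cite{OAIF}, the factors $L(\bbF_r)$ are all isomorphic; we do not use this.

Several ideas in the proof come from elsewhere. The underlying non-linear map is a non-commutative form of $\xi\mapsto\xi|\xi|^{it}$, which goes back to Kalton and Peck \cite{KP} and to the interpolation theory of Rochberg and Weiss \cite{RW}. Kalton and Ostrovskii \cite{KO} used the Schwarz lemma to show that complex interpolation scales are continuous for the Kadets distance, and Theorem~B is an analogue for algebras. The linearization of polynomials is due to Haagerup and Thorbj{\o}rnsen \cite{HT}, in the self-adjoint form of Anderson \cite{And}. Our normalization of the Dyson equation is modelled on the balanced polar decomposition of Ajanki, Erd\H{o}s and Kr\"uger \cite{AEK}. Singular spectral measures were used to distinguish free Bogoljubov crossed products from free group factors by Houdayer and Shlyakhtenko \cite{HS} and by Hayes \cite{Hay}.

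\medskip

Section~\ref{sec:prelim} contains the definitions and the main statements. Section~\ref{sec:deform} is the core of the paper and proves Theorem~B. In Section~\ref{sec:free} we apply it to a non-singular odometer action and prove Theorem~A. The applications are in Section~\ref{sec:appl}, and Section~\ref{sec:open} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and notation}

For a tracial von Neumann algebra $(M,\tau)$, let $M_{\le1}$ be the operator-norm unit ball. Put $\langle x,y\rangle=\tau(xy^*)$ and $\|x\|_2=\langle x,x\rangle^{1/2}$. We call $M$ separable if its predual is. The following notions, except for the last one, are from \cite{AT}.

\begin{definition}\label{def:approx}
A map $\varphi\colon N_{\le1}\to M_{\le1}$ is a \emph{$\delta$-unital $L^2$-$\delta$-$*$-homomorphism} if each of
\begin{gather*}
\varphi(x+y)-\varphi(x)-\varphi(y),\qquad \varphi(\lambda x)-\lambda\varphi(x),\\
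\varphi(xy)-\varphi(x)\varphi(y),\qquad \varphi(x^*)-\varphi(x)^*,\qquad \varphi(1)-1
\end{gather*}
has $2$-norm at most $\delta$ whenever $x,y\in N_{\le1}$ and $|\lambda|\le1$, and $x+y\in N_{\le 1}$ in the first case. It is a \emph{$\delta$-$*$-isomorphism} if in addition its range is $\delta$-dense in $M_{\le1}$ for the $2$-norm. We say that $M$ is \emph{approximately isomorphic} to $N$ if there is a $\delta$-$*$-isomorphism $N_{\le1}\to M_{\le1}$ for every $\delta>0$.
\end{definition}

The algebra $N$ is \emph{Ulam stable} if for every $\eps>0$ there is $\delta>0$ such that every $\delta$-unital $L^2$-$\delta$-$*$-homomorphism from $N$ to a II$_1$-factor $M$ is uniformly $\eps$-close on $N_{\le1}$ to a unital normal $*$-homomorphism $N\to M^\alpha$ with $|\alpha-1|<\eps$. The distance is measured in the $2$-norm of a semifinite amplification containing $M$ and $M^\alpha$ as corners.

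If $N$ is a finite factor, then $\delta$-$*$-isomorphisms defined on $N_{\le1}$ preserve $2$-norms and distances up to an additive error which tends to $0$ with $\delta$. This follows from \cite[Corollary~2.6]{AT}, applied to $(x-y)/2$. Hence compositions and approximate inverses of $\delta$-$*$-isomorphisms between II$_1$-factors are $\delta'$-$*$-isomorphisms, with $\delta'\to0$ as $\delta\to0$. In particular, approximate isomorphism is an equivalence relation on II$_1$-factors.

We write $L(\bbF_r)$, $1<r\le\infty$, for the interpolated free group factors \cite{Dyk,Rad}. They satisfy $L(\bbF_r)^\alpha\cong L(\bbF_{1+(r-1)/\alpha^2})$.

\begin{theorema}
For every $r\in(1,\infty]$ there is a separable {\rm II}$_1$-factor which is approximately isomorphic to $L(\bbF_r)$, and none of whose amplifications embeds into an interpolated free group factor.
\end{theorema}

It rests on the following result, whose notation is explained in the next two subsections.

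\begin{theoremb}
There is a universal constant $C$ with the following property. Let $(B,\tau)$ be a tracial von Neumann algebra, unitally contained in a $\sigma$-finite von Neumann algebra $\cN$, and put $M_t=\Phi(B,L_{1/2+it}(\cN))$. Then for all $s,t\in\bbR$ there is a $C|t-s|^{1/2}$-$*$-isomorphism from $M_s$ to $M_t$.
\end{theoremb}

The \emph{tracial reduced power} of $M$ is the quotient of $\ell^\infty(\bbN,M)$ by the ideal of sequences with $\|x_k\|_2\to0$. Throughout, $\cU$ is a non-principal ultrafilter on $\bbN$.

\begin{lemma}\label{lem:ultra}
Let $N$ be a {\rm II}$_1$-factor, let $M$ be tracial, and let $\varphi_k\colon N_{\le1}\to M_{\le1}$ be $\delta_k$-$*$-isomorphisms with $\delta_k\to0$. Then $(x_k)\mapsto(\varphi_k(x_k))$ induces an isomorphism of the tracial reduced powers, and an isomorphism $N^{\cU}\cong M^{\cU}$ for every $\cU$. In particular, $M$ is a {\rm II}$_1$-factor.
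\end{lemma}

\begin{proof}
Contractions in these quotients lift to sequences of contractions. The $\varphi_k$ are asymptotically isometric and asymptotically surjective, so they induce a bijection between the unit balls. It satisfies the relations of Definition~\ref{def:approx} exactly, and thus extends by scaling to a $*$-isomorphism. The center of $M$ is contained in that of $M^{\cU}$, and $M^{\cU}$ is infinite-dimensional. This gives the last assertion.
\end{proof}

\subsection{Operator-valued circular systems}

We recall Shlyakhtenko's construction \cite{Shl}, following \cite[Section~3]{KV}. Let $(B,\tau)$ be tracial and let $H$ be a normal Hilbert $B$-bimodule. The \emph{marginals} $S_\pm\in L^1(B)_+$ of a vector $\xi\in H$ are defined by
\[
\|b\xi\|^2=\tau(bS_+b^*),\qquad \|\xi b\|^2=\tau(b^*S_-b)\qquad(b\in B).
\]
The vector $\xi$ is \emph{bounded} if both marginals lie in $B$. Put $K=H\oplus\overline H$. On the Fock space $L^2(B)\oplus\bigoplus_{m\ge1}K^{\otimes_Bm}$ consider the operators $c(\xi)=\ell(\xi)+\ell(\bar\xi)^*$, where $\xi\in H$ is bounded and $\ell$ denotes left creation. Let $\Phi(B,H)$ be the von Neumann algebra generated by $B$ and these operators.

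The vacuum state is a faithful trace on $\Phi(B,H)$. It identifies $L^2(\Phi(B,H))$ with the Fock space, $c(\xi)$ with $\xi$, and $c(\xi)^*$ with $\bar\xi$. If $H$ is the sum of $d$ copies of the coarse bimodule $L^2(B)\otimes L^2(B)$, where $1\le d\le\infty$, then
\begin{equation}\label{eq:coarse}
\Phi(B,H)\cong B*L(\bbF_{2d}).
\end{equation}

The construction commutes with passing to matrices, that is, $\Mat_n(\Phi(B,H))=\Phi(\Mat_n(B),\Mat_n(H))$. On matrices we use the \emph{non-normalized} trace $\Tr$ to define inner products, $p$-norms and marginals. The trace-preserving expectation onto $\Mat_n(B)$ is denoted by $E$. For a bounded $\xi\in\Mat_n(H)$, put
\[
X(\xi)=c(\xi)+c(\xi)^*,\qquad \eta_\xi(Z)=E\bigl(X(\xi)ZX(\xi)\bigr)\quad(Z\in\Mat_n(B)).
\]
The map $\eta_\xi$ is completely positive and symmetric with respect to $\Tr$. As $H$ and $\overline H$ are orthogonal,
\begin{equation}\label{eq:eta}
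\langle\eta_\xi(Z),Z'\rangle=\langle\xi Z,Z'\xi\rangle+\langle Z\xi,\xi Z'\rangle,
\qquad \eta_\xi(1)=S_++S_-.
\end{equation}
The element $X(\xi)$ is $\Mat_n(B)$-valued semicircular with covariance $\eta_\xi$, so it satisfies the \emph{Dyson equation} \cite{Spe,HRS}: if $a\in\Mat_n(B)$ has positive invertible imaginary part, then $G=E((a-X(\xi))^{-1})$ is invertible and
\begin{equation}\label{eq:dyson}
a=G^{-1}+\eta_\xi(G).
\end{equation}

\subsection{Bimodules twisted by the modular flow}

Let $\cN$ be a $\sigma$-finite von Neumann algebra. We use Haagerup's $L^p$-spaces \cite{Terp} with complex exponents, as in \cite{Yam}. For $\re z\ge0$, let $L_z(\cN)$ be the space of measurable operators affiliated with the continuous core of $\cN$ on which the dual action at time $s$ is multiplication by $e^{-zs}$. Then $L_0=\cN$, $L_zL_w\subset L_{z+w}$ and $L_z^*=L_{\bar z}$. The space $L_1$ is the predual of $\cN$, with its canonical functional $\tr$. For positive $\rho\in L_1$ we have $\rho^z\in L_z$, where all powers are taken to be zero on the kernel of $\rho$. Put
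\[
H_t=L_{1/2+it}(\cN),\qquad \langle\xi,\zeta\rangle=\tr(\xi\zeta^*)=\tr(\zeta^*\xi).
\]
This is a normal Hilbert $\cN$-bimodule. Indeed, if $d\in L_1$ is the density of a faithful normal state, then $d^{it}$ is unitary and $H_t=H_0d^{it}$. So $H_t$ is the standard bimodule $H_0=L^2(\cN)$ with the right action twisted by the modular automorphism at time $t$.

We need three standard facts, which also apply to $\Mat_n(\cN)$.
\begin{enumerate}
\item[(i)] Every vector in $H_t$ is uniquely of the form $v\rho^{1/2+it}$, where $\rho\in L_1$ is positive and $v\in\cN$ is a partial isometry such that $v^*v$ is the support of $\rho$. This is the polar decomposition.
\item[(ii)] Left or right multiplication by a contraction in $L_{is}$ is a contraction $H_t\to H_{t+s}$.
\item[(iii)] For $x,x'\in\cN$, the function $z\mapsto\tr(x'\rho^{1/2+z}x\rho^{1/2-z})$ is continuous on the strip $|\re z|\le\frac12$, holomorphic in its interior, and bounded by $\|x\|\|x'\|\tr(\rho)$. This is the KMS condition on the support of $\rho$.
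\end{enumerate}

\section{Deformation of circular systems}\label{sec:deform}

Fix $B\subset\cN$ as in Theorem~B and put $M_t=\Phi(B,H_t)$. There may be no non-zero bounded $B$-bimodule map from $H_s$ to $H_t$. So we do not move the generators of $M_s$, but move each element separately, using a presentation of it by a resolvent. The proof has four steps.

\emph{Step 1:} We deform a bounded vector without changing its marginals. Its covariance then extends to a holomorphic family of contractions, see Lemma~\ref{lem:interpolation}.

\emph{Step 2:} We deform the associated resolvent without changing its expectation. Inner products between its entries then satisfy a Lipschitz estimate which is independent of all choices, see Proposition~\ref{prop:overlap}.

\emph{Step 3:} Every contraction over $M_s$ is approximated by such entries, see Lemma~\ref{lem:density}.

\emph{Step 4:} This gives an almost isometric map between the unit balls. A $2\times2$ matrix argument shows that it is almost multiplicative, see Theorem~\ref{thm:deformation}.

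\begin{definition}\label{def:system}
A \emph{system} of size $n$ consists of a self-adjoint $f\in\Mat_n(B)$, a bounded vector $\xi=v\rho^{1/2}\in\Mat_n(H_0)$ with marginals $S_\pm$, and positive invertible $T_\pm\in\Mat_n(B)$. With $q=(1+f^2)^{-1/2}$, we require that
\[
S_\pm\le T_\pm,\qquad S_\pm T_\pm=T_\pm S_\pm,\qquad T_++T_-\le\theta q^2\ \text{ for some }\theta<1.
\]
\end{definition}

Given a system and $t\in\bbR$, put
\[
\xi_t=T_+^{-it/2}\,v\rho^{1/2+it}\,T_-^{-it/2}\in\Mat_n(H_t).
\]
The vector $\zeta=v\rho^{1/2+it}$ satisfies $\zeta\zeta^*=v\rho v^*$ and $\zeta^*\zeta=\rho$, so its marginals are $S_\pm$. Since $T_\pm$ commutes with $S_\pm$, the marginals of $\xi_t$ are $S_\pm$ as well. Write $X_t=X(\xi_t)\in\Mat_n(M_t)$ and $\eta_t=\eta_{\xi_t}$, and put
\[
G=f-i,\qquad y=q^2-S_+-S_-,\qquad a_t=G^{-1}+\eta_t(G).
\]
Then $y$ is positive and invertible, and $y\le q^2\le q\le1$. By \eqref{eq:eta} we have $\im a_t=q^2-\eta_t(1)=y$ for every $t$. We may therefore define
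\[
R_t=(a_t-X_t)^{-1},\qquad u_t=1-2i\,y^{1/2}R_t\,y^{1/2}.
\]
The identity
\begin{equation}\label{eq:ward}
R_t\,y\,R_t^*=R_t^*\,y\,R_t=-\im R_t
\end{equation}
shows that $u_t$ is a unitary in $\Mat_n(M_t)$.

A \emph{section} is a family $x=(x_t)_{t\in\bbR}$ of the form $x_t=(u_t)_{jk}\in(M_t)_{\le1}$, for some system and some indices $j,k$. All of the above is compatible with direct sums of systems. Hence any two sections come from a common system.

\begin{lemma}\label{lem:interpolation}
For every system there is a holomorphic family of operators $A(z)$ on $L^2(\Mat_n(B))$, defined for $|\re z|<\frac12$, such that $\|A(z)\|\le\theta$ and
\[
A(it)\bigl(q^{1/2}Zq^{1/2}\bigr)=q^{-1/2}\eta_t(Z)q^{-1/2}\qquad(t\in\bbR,\ Z\in\Mat_n(B)).
\]
\end{lemma}

\begin{proof}
Write $|Z|_\pm=\|T_\pm^{1/4}ZT_\pm^{1/4}\|_2$. For $Z,Z'\in\Mat_n(B)$ put
\[
W=T_-^{-z/2}ZT_-^{z/2},\qquad W'=T_+^{z/2}Z'^*T_+^{-z/2},
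\]
and
\[
F(z;Z,Z')=\tr\bigl(W'v\rho^{1/2+z}\,W\rho^{1/2-z}v^*\bigr).
\]
Both $W$ and $W'$ are entire in $z$ and bounded on the strip $|\re z|\le\frac12$. By (iii), $F$ is bounded and continuous on this strip and holomorphic inside. Moreover,
\[
F(it;Z,Z')=\tr(\xi_tZ\xi_t^*Z'^*)=\langle\xi_tZ,Z'\xi_t\rangle.
\]

We estimate $F$ on the boundary, using (ii), the Cauchy--Schwarz inequality and $S_\pm\le T_\pm$. For $z=\frac12+it$,
\begin{align*}
|F|&=\bigl|\tr\bigl(W'\xi\cdot\rho^{it}\rho^{1/2}W\rho^{-it}v^*\bigr)\bigr|
\le\|W'\xi\|\,\|\xi W\|\\
&\le\|W'T_+^{1/2}\|_2\,\|T_-^{1/2}W\|_2=|Z'|_+|Z|_-.
\end{align*}
For $z=-\frac12+it$,
\begin{align*}
|F|&=\bigl|\tr\bigl(v\rho^{it}W\rho^{1/2}\rho^{-it}\cdot\xi^*W'\bigr)\bigr|
\le\|\xi W^*\|\,\|W'^*\xi\|\\
&\le\|WT_-^{1/2}\|_2\,\|T_+^{1/2}W'\|_2=|Z|_-|Z'|_+.
\end{align*}
By the three lines theorem, $|F(z;Z,Z')|\le|Z|_-|Z'|_+$ on the whole strip. The sesquilinear form
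\[
F(z;Z,Z')+\overline{F(-\bar z;Z',Z)}
\]
is holomorphic in $z$. By \eqref{eq:eta} it equals $\langle\eta_t(Z),Z'\rangle$ at $z=it$. Its modulus is at most
\[
|Z|_-|Z'|_++|Z|_+|Z'|_-\le\bigl(|Z|_+^2+|Z|_-^2\bigr)^{1/2}\bigl(|Z'|_+^2+|Z'|_-^2\bigr)^{1/2}.
\]
We define $A(z)$ by declaring this form to be $\langle A(z)(q^{1/2}Zq^{1/2}),q^{1/2}Z'q^{1/2}\rangle$. It remains to check that
\begin{equation}\label{eq:concave}
|Z|_+^2+|Z|_-^2\le\theta\,\|q^{1/2}Zq^{1/2}\|_2^2 .
\end{equation}

This is the Wigner--Yanase concavity inequality. To see it, let $\mathsf L_b$ and $\mathsf R_b$ denote left and right multiplication by $b$ on $L^2(\Mat_n(B))$, and put $\mathsf C=\sum_\pm \mathsf L_{T_\pm}^{1/2}\mathsf R_{T_\pm}^{1/2}$. Then
\[
\begin{pmatrix}\theta\mathsf L_q^2&\mathsf C\\ \mathsf C&\theta\mathsf R_q^2\end{pmatrix}
\ge\sum_\pm\begin{pmatrix}\mathsf L_{T_\pm}&\mathsf L_{T_\pm}^{1/2}\mathsf R_{T_\pm}^{1/2}\\[2pt] \mathsf L_{T_\pm}^{1/2}\mathsf R_{T_\pm}^{1/2}&\mathsf R_{T_\pm}\end{pmatrix}\ge0.
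\]
A positive off-diagonal entry of a positive $2\times2$ operator matrix is dominated by the geometric mean of the diagonal entries \cite{PW}. Thus $\mathsf C\le\theta\mathsf L_q\mathsf R_q$, which is \eqref{eq:concave}.
\end{proof}

The element $U=qG$ is unitary. Let $\Theta$ be the unitary operator $Y\mapsto UYU^*$ on $L^2(\Mat_n(B))$, and put
\[
D(z)=\bigl(1-\Theta A(z)\bigr)^{-1}.
\]
This is holomorphic in the open strip, and $\re D(z)\ge0$ because $\Theta A(z)$ is a strict contraction.

\begin{lemma}\label{lem:expansion}
For every system, every $t\in\bbR$ and every $P\in\Mat_n(B)$, we have $E(R_t)=G$ and
\[
q^{1/2}E(R_tPR_t^*)q^{1/2}=D(it)\,\Theta\bigl(q^{-1/2}Pq^{-1/2}\bigr).
\]
\end{lemma}

\begin{proof}
We drop the index $t$ and view $X$ as a vector of degree one in the Fock space over $\Mat_n(B)$. Define vectors $Q_m$ of degree $m$ by $Q_{-1}=0$, $Q_0=G$ and $Q_{m+1}=GX\otimes Q_m$. They are Wick words, and hence elements of $\Mat_n(M_t)$. As $X$ acts by creation plus annihilation,
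\begin{equation}\label{eq:recursion}
XQ_m=G^{-1}Q_{m+1}+\eta(G)Q_{m-1}.
\end{equation}
The definition of the relative tensor product gives, for $Z\in\Mat_n(B)$,
\[
\langle Q_{m+1}P,ZQ_{m+1}\rangle=\langle\eta(G^*Z^*G)Q_mP,Q_m\rangle .
\]
Since $\eta$ is symmetric, this means that
\[
E(Q_{m+1}PQ_{m+1}^*)=G\,\eta\bigl(E(Q_mPQ_m^*)\bigr)G^*.
\]
Using $q^{1/2}G=Uq^{-1/2}$, we obtain by induction
\begin{equation}\label{eq:term}
q^{1/2}E(Q_mPQ_m^*)q^{1/2}=\bigl(\Theta A(it)\bigr)^m\,\Theta\bigl(q^{-1/2}Pq^{-1/2}\bigr).
\end{equation}
With $P=1$ this shows that $\|Q_m\|_2^2=O(\theta^m)$. So $Q=\sum_mQ_m$ converges in $L^2$. Summing \eqref{eq:recursion} gives $(G^{-1}+\eta(G)-X)Q=1$, whence $Q=R$ and $E(R)=G$. Different degrees are orthogonal sub-bimodules, so the second assertion follows by summing \eqref{eq:term}.
\end{proof}

The norm of $D(it)$ is not bounded uniformly over all systems. The point of the next proof is that the coefficients of $D(it)$ which we need are uniformly bounded.

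\begin{proposition}\label{prop:overlap}
For all sections $x,x'$ and all $s,t\in\bbR$,
\[
\bigl|\langle x_t,x'_t\rangle-\langle x_s,x'_s\rangle\bigr|\le8\bigl(e^{\pi|t-s|}-1\bigr).
\]
\end{proposition}

\begin{proof}
Choose a common system, with $x_t=(u_t)_{jk}$ and $x'_t=(u_t)_{lm}$. The matrix units $P=e_{km}$ and $P'=e_{jl}$ have operator norm and $1$-norm equal to $1$, and $\langle x_t,x_t'\rangle=\langle u_tPu_t^*,P'\rangle$. Put
\[
\beta=q^{-1/2}y^{1/2}Py^{1/2}q^{-1/2},\qquad \beta'=q^{-1/2}y^{1/2}P'y^{1/2}q^{-1/2}.
\]
Since $y\le q$, we have $\|\beta\|_1\le1$ and $\|\beta'\|_1\le1$. Expand $u_tPu_t^*$. By Lemma~\ref{lem:expansion}, the terms containing at most one resolvent contribute a constant independent of $t$, and
\begin{equation}\label{eq:overlap}
\langle x_t,x_t'\rangle=\text{constant}+4\,\langle D(it)\Theta\beta,\beta'\rangle.
\end{equation}
The formula of Lemma~\ref{lem:expansion} and its adjoint give
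\begin{align*}
D(is)\Theta\beta&=q^{1/2}E\bigl(R_s\,y^{1/2}Py^{1/2}R_s^*\bigr)q^{1/2},\\
\Theta^*D(is)^*\beta'&=q^{1/2}E\bigl(R_s^*\,y^{1/2}P'y^{1/2}R_s\bigr)q^{1/2}.
\end{align*}
The right-hand sides are completely positive in $P$ and $P'$, respectively. By \eqref{eq:ward} and $\im E(R_s)=-1$, both maps send $1$ to $q$. So $D(is)\Theta\beta$ and $D(is)^*\beta'$ have operator norm at most $1$. Pairing with elements of $1$-norm at most $1$, we get
\begin{equation}\label{eq:energy}
\re\langle D(is)\Theta\beta,\Theta\beta\rangle\le1,\qquad \re\langle D(is)\beta',\beta'\rangle\le1.
\end{equation}

A holomorphic function $g$ on the unit disc with $\re g\ge0$ satisfies
\[
|g(w)-g(0)|\le\frac{2|w|}{1-|w|}\,\re g(0).
\]
The map $w=\tan(\pi(z-is)/2)$ identifies the strip with the disc. At $z=it$ we have $2|w|/(1-|w|)=\kappa$, where $\kappa=e^{\pi|t-s|}-1$. Therefore
\[
\bigl|\langle(D(it)-D(is))Y,Y\rangle\bigr|\le\kappa\,\re\langle D(is)Y,Y\rangle\qquad\bigl(Y\in L^2(\Mat_n(B))\bigr).
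\]
By polarization and the parallelogram law,
\[
\bigl|\langle(D(it)-D(is))Y,Y'\rangle\bigr|\le\kappa\,\bigl(\re\langle D(is)Y,Y\rangle+\re\langle D(is)Y',Y'\rangle\bigr).
\]
Take $Y=\Theta\beta$ and $Y'=\beta'$, and apply \eqref{eq:overlap} and \eqref{eq:energy}.
\end{proof}

We now show that there are enough sections. Call a matrix over $M_s$ \emph{affine} if its entries have the form $b+c(\zeta)+c(\zeta')^*$, with $b\in B$ and $\zeta,\zeta'\in H_s$ bounded. For self-adjoint $L$, write $\mathcal C(L)=1-2i(L+i)^{-1}$ for the Cayley transform.

\begin{lemma}\label{lem:pencil}
For every self-adjoint affine $L\in\Mat_n(M_s)$ there is a system with $u_s=\mathcal C(L)$. If $L\in\Mat_n(B)$, it can be chosen with $u_t=\mathcal C(L)$ for all $t$.
\end{lemma}

\begin{proof}
The element $y=-\im E((L+i)^{-1})=E((L^2+1)^{-1})$ is positive and invertible. Write
\[
y^{1/2}(L+i)y^{1/2}=a-X(\zeta),
\]
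with $a\in\Mat_n(B)$, $\im a=y$, and $\zeta\in\Mat_n(H_s)$ bounded. Then
\[
G=E\bigl((a-X(\zeta))^{-1}\bigr)=y^{-1/2}E\bigl((L+i)^{-1}\bigr)y^{-1/2}
\]
has imaginary part $-1$. So $G=f-i$ with $f$ self-adjoint. Let $q=(1+f^2)^{-1/2}$, and let $S_\pm$ be the marginals of $\zeta$. Taking imaginary parts in \eqref{eq:dyson} gives $y=q^2-S_+-S_-$.

Choose $\eps>0$ with $3\eps\le y$ and put $T_\pm=S_\pm+\eps$. Then $T_++T_-\le q^2-\eps\le(1-\eps)q^2$. By (i) we can write $T_+^{is/2}\zeta T_-^{is/2}=v\rho^{1/2+is}$. The vector $\xi=v\rho^{1/2}$ has marginals $S_\pm$, so $(f,\xi,T_\pm)$ is a system. It satisfies $\xi_s=\zeta$, and $a_s=a$ by \eqref{eq:dyson}. Hence $u_s=\mathcal C(L)$. If $L\in\Mat_n(B)$, then $\xi=0$ and nothing depends on $t$.
\end{proof}

\begin{lemma}\label{lem:density}
Let $W\in\Mat_k(M_s)$ be a contraction and let $\eps>0$. There are sections $x^{jl}$, $1\le j,l\le k$, such that $\|x^{jl}_s-W_{jl}\|_2\le\eps$ and the matrix $(x_t^{jl})_{j,l}$ is a contraction for every $t$. If $W\in\Mat_k(B)$, the sections can be chosen constant with values in $B$.
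\end{lemma}

\begin{proof}
A contraction is a corner of a unitary of twice the size, so we may assume that $W$ is unitary. Cayley transforms of bounded self-adjoint elements are $2$-norm dense in the unitary group, and $\mathcal C$ is Lipschitz for the $2$-norm. So we may assume that $W=\mathcal C(w+w^*)$, where $w$ is a sum of products of affine matrices.

Such a $w$ can be written as $\alpha(1-J)^{-1}\gamma$, where $\alpha,\gamma$ are rectangular scalar matrices and $J$ is affine and strictly upper triangular. For a single product, place its factors on the block superdiagonal of $J$; for a sum, take the direct sum. Put
\[
V=\begin{pmatrix}\alpha&\gamma^*\end{pmatrix},\quad
Y=-\begin{pmatrix}0&1-J^*\\1-J&0\end{pmatrix},\quad
L_\lambda=\begin{pmatrix}0&\lambda V\\ \lambda V^*&\lambda^2Y\end{pmatrix}
\]
for $\lambda>0$. Then $L_\lambda$ is self-adjoint and affine, $Y$ is invertible, and $-VY^{-1}V^*=w+w^*$. By the Schur complement formula, the upper left $k\times k$ corner of $(L_\lambda+i)^{-1}$ is
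\[
\bigl(i-V(Y+i\lambda^{-2})^{-1}V^*\bigr)^{-1}.
\]
This converges in norm to $(w+w^*+i)^{-1}$ as $\lambda\to\infty$. Apply Lemma~\ref{lem:pencil} to $L_\lambda$ for large $\lambda$, and take the upper left corner of $u_t$. If $W\in\Mat_k(B)$, the whole construction can be carried out over $B$.
\end{proof}

\begin{theorem}\label{thm:deformation}
There is a universal constant $C$ such that for all $B\subset\cN$ as above and all $s,t\in\bbR$ there is a $C|t-s|^{1/2}$-$*$-isomorphism $\varphi\colon(M_s)_{\le1}\to(M_t)_{\le1}$ with
\[
\|\varphi(b)-b\|_2\le C|t-s|^{1/2}\qquad(b\in B_{\le1}).
\]
\end{theorem}

\begin{proof}
Put $\delta=|t-s|^{1/2}$. We may assume that $0<\delta\le1$. All implied constants below are universal. For each $x\in(M_s)_{\le1}$, use Lemma~\ref{lem:density} to choose a section $\hat x$ with $\|\hat x_s-x\|_2\le\delta^2$, and define
\[
\varphi(x)=\hat x_t.
\]
Expanding squares and using Proposition~\ref{prop:overlap}, we find
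\begin{equation}\label{eq:linear}
\Bigl\|\sum_{j=1}^5\lambda_j\varphi(x_j)\Bigr\|_2^2=\Bigl\|\sum_{j=1}^5\lambda_jx_j\Bigr\|_2^2+O(\delta^2)
\end{equation}
for contractions $x_j$ and scalars $|\lambda_j|\le1$. In the same way, every section $z$ satisfies
\begin{equation}\label{eq:section}
\|\varphi(x)-z_t\|_2^2=\|x-z_s\|_2^2+O(\delta^2).
\end{equation}
By \eqref{eq:linear}, $\varphi$ is additive and homogeneous up to $O(\delta)$. Applying \eqref{eq:section} to constant sections gives $\|\varphi(b)-b\|_2=O(\delta)$ for $b\in B_{\le1}$, in particular for $b=1$. Applying it with $x=z_s$ shows that each $z_t$ is within $O(\delta)$ of the range of $\varphi$. By Lemma~\ref{lem:density} at the parameter $t$, the range is therefore $O(\delta)$-dense.

For multiplicativity, let $u,w\in M_s$ be unitaries. Apply Lemma~\ref{lem:density}, with $\eps=\delta^2$, to the unitary
\[
W=\frac1{\sqrt2}\begin{pmatrix}1&u^*w\\u&-w\end{pmatrix},
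\]
and let $W'\in\Mat_2(M_t)$ be the resulting contraction. Proposition~\ref{prop:overlap} gives $\Tr(W'^*W')=2+O(\delta^2)$. Since $0\le1-W'^*W'\le1$,
\[
\|1-W'^*W'\|_2^2\le\Tr(1-W'^*W')=O(\delta^2).
\]
On the other hand, by \eqref{eq:linear} and \eqref{eq:section}, $W'$ is within $O(\delta)$ of
\[
\frac1{\sqrt2}\begin{pmatrix}1&\varphi(u^*w)\\ \varphi(u)&-\varphi(w)\end{pmatrix}.
\]
The upper right entry of $W'^*W'$ now shows that
\[
\|\varphi(u^*w)-\varphi(u)^*\varphi(w)\|_2=O(\delta).
\]
The case $w=1$ shows that $\varphi$ preserves adjoints of unitaries up to $O(\delta)$. Hence it also preserves their products up to $O(\delta)$.

Finally, in a finite von Neumann algebra each contraction is the average of two unitaries, and so a product of two contractions is the average of four products of unitaries. By \eqref{eq:linear}, both estimates extend to the whole unit ball.
\end{proof}

\begin{remark}\label{rem:corner}
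If $p\in B$ is a non-zero projection, then $\varphi(pxp)$ is within $O(\delta)$ of $p\varphi(x)p$. Hence $x\mapsto p\varphi(x)p$ is an $O(\delta\,\tau(p)^{-1/2})$-$*$-isomorphism from $pM_sp$ to $pM_tp$. The same applies to projections in $\Mat_k(B)$, by using the inclusion $\Mat_k(B)\subset\Mat_k(\cN)$.
\end{remark}

\section{Free group factors are not isolated}\label{sec:free}

Let a countable group $\Gamma$ act non-singularly on a standard probability space $(\Omega,\mu)$. The \emph{twisted Koopman representations} on $L^2(\Omega,\mu)$ are
\[
\pi_t(g)F=\Bigl(\frac{d\,g_*\mu}{d\mu}\Bigr)^{1/2+it}\,F\circ g^{-1}.
\]
Up to unitary equivalence they depend only on the class of $\mu$, so we may also allow $\sigma$-finite measures. Take
\[
B=L(\Gamma)\subset\cN=L^\infty(\Omega,\mu)\rtimes\Gamma,
\]
and denote the group unitaries by $\lambda_g$.

\begin{lemma}\label{lem:koopman}
The $B$-bimodule $H_t$ is isomorphic to $L^2(\Omega,\mu)\otimes\ell^2(\Gamma)$ with
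\[
\lambda_g(F\otimes\delta_h)\lambda_k=\pi_t(g)F\otimes\delta_{ghk}.
\]
If $\pi_t$ is the sum of $d$ copies of the regular representation, then $M_t\cong L(\Gamma)*L(\bbF_{2d})$.
\end{lemma}

\begin{proof}
Let $\rho\in L_1(\cN)$ be the density of the state obtained by composing $\mu$ with the canonical expectation onto $L^\infty(\Omega)$. It commutes with $L^\infty(\Omega)$, and $\lambda_g\rho\lambda_g^*=\frac{d\,g_*\mu}{d\mu}\rho$. Hence $F\otimes\delta_h\mapsto F\rho^{1/2+it}\lambda_h$ is the required unitary. The bimodule associated in this way with the regular representation is the coarse bimodule, so the last assertion follows from \eqref{eq:coarse}.
\end{proof}

Thus $M_t$ is the free Bogoljubov crossed product associated with $\pi_t$, regarded as an orthogonal representation; see \cite[Remark~3.5]{KV}. For a unit vector $F$, the element $c(F\otimes\delta_e)$ is a standard circular element. It has operator norm $2$ and generates a copy of $L(\bbF_2)$. The conjugation action of $\Gamma$ on the subspace $L^2(\Omega)\otimes\delta_e$ of $L^2(M_t)$ is $\pi_t$.

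From now on let $\Lambda=\bigoplus_{k\ge1}\bbZ/2$ act on $\Omega=\prod_{k\ge1}\bbZ/2$ by translation. Given a sequence $l=(l_k)$ of positive numbers, equip $\Omega$ with the product of the probability measures $\mu_k$ defined by $\mu_k(1)/\mu_k(0)=e^{-l_k}$. Write $\pi_t^l$ for the twisted Koopman representations. Call $l$ \emph{triadic} if each $l_k$ belongs to $\{1,3,9,\dots\}$ and $l_k\to\infty$. Put
\[
t_j=\frac{\pi}{2\cdot3^j}\qquad(j\ge1).
\]

\begin{lemma}\label{lem:odometer}
The representation $\pi_t^l$ is cyclic. Its spectral measure is the product measure on $\widehat\Lambda=\{\pm1\}^{\bbN}$ whose $k$-th coordinate has mean
\[
m_k(t)=\frac{\cos(tl_k)}{\cosh(l_k/2)}.
\]
If $l$ is triadic, then $\pi^l_{t_j}$ is equivalent to the regular representation for every $j$.
\end{lemma}

\begin{proof}
Let $g_k$ be the $k$-th generator. The function $\pi^l_t(g_k)1$ is a non-constant function of the $k$-th coordinate. For $g\in\Lambda$, the function $\pi_t^l(g)1$ is the product of these functions over the support of $g$. So the orbit of $1$ spans all cylinder functions, and $1$ is cyclic. The formula for the spectral measure follows from independence and
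\[
\langle\pi_t^l(g_k)1,1\rangle=\sum_{x\in\bbZ/2}\mu_k(x+1)^{1/2+it}\mu_k(x)^{1/2-it}=m_k(t).
\]
If $l$ is triadic, then $t_jl_k$ is an odd multiple of $\pi/2$ for all but finitely many $k$, and then $m_k(t_j)=0$. For the remaining $k$ we have $|m_k(t_j)|<1$. So the spectral measure is equivalent to Haar measure.
\end{proof}

We will use Kakutani's theorem \cite{Kak} in the following form: two product measures on $\{\pm1\}^{\bbN}$ with means $m_k$ and $m_k'$ are mutually singular if $\sum_k(m_k-m_k')^2=\infty$.

We also use a theorem of Hayes, Jekel and Kunnawalkam Elayavalli \cite[Theorem~1.1]{HJK}. It rests on the solution of the Peterson--Thom conjecture by Hayes, Belinschi--Capitaine and Bordenave--Collins. It states that if $1<r<\infty$ and $P\subset L(\bbF_r)$ is maximal amenable, then the $P$-bimodule $L^2(L(\bbF_r))\ominus L^2(P)$ embeds into a multiple of the coarse $P$-bimodule.

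\begin{theorem}\label{thm:main}
For every $r\in(1,\infty]$ there is a separable {\rm II}$_1$-factor $M$ such that
\begin{enumerate}
\item[\rm(a)] $M$ is approximately isomorphic to $L(\bbF_r)$;
\item[\rm(b)] no amplification of $M$ embeds into an interpolated free group factor;
\item[\rm(c)] $M$ has $1$-bounded entropy $h(M)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $l_k$ be the largest power of $3$ not exceeding $\log(k+2)$. This sequence is triadic, and
\[
\sum_km_k(0)^2\ge\sum_ke^{-l_k}\ge\sum_k\frac1{k+2}=\infty.
\]
By Kakutani's theorem, $\pi_0^l$ is disjoint from the regular representation. We first show that $M_0$ has the required properties for $r=3$.

(a) The algebra $B=L(\Lambda)$ is isomorphic to $L(\bbZ)$. By Lemmas~\ref{lem:koopman} and~\ref{lem:odometer}, $M_{t_j}\cong B*L(\bbF_2)\cong L(\bbF_3)$ for every $j$. Since $t_j\to0$, Theorem~\ref{thm:deformation} shows that $M_0$ is approximately isomorphic to $L(\bbF_3)$. It is a II$_1$-factor by Lemma~\ref{lem:ultra}.

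(b) Suppose that the assertion fails. After amplifying, and using $L(\bbF_\infty)\subset L(\bbF_2)$, we get a unital inclusion $M_0\subset N=L(\bbF_{r'})$ with $r'$ finite. Let $P\subset N$ be a maximal amenable subalgebra containing $B$. By the theorem quoted above, $L^2(N)\ominus L^2(P)$ embeds into a multiple of the coarse $B$-bimodule. So the conjugation action of $\Lambda$ on it is contained in a multiple of the regular representation. Since $\pi_0^l$ is disjoint from the regular representation, the orthogonal projection onto $L^2(N)\ominus L^2(P)$ vanishes on $L^2(\Omega)\otimes\delta_e$. Thus $P$ contains the circular element $c(1\otimes\delta_e)$. This contradicts amenability.

(c) By the same disjointness, every bounded $B$-bimodule map from $L^2(M_0)$ to the coarse bimodule vanishes on the elements $c(F\otimes\delta_e)$ and on $B$. These generate $M_0$. By \cite[Theorem~3.8]{Hay}, the algebra generated by the common kernel of all such maps has the same $1$-bounded entropy in the presence of $M_0$ as $B$. Since $B$ is hyperfinite, $h(M_0)\le0$. Equality holds because $M_0\subset L(\bbF_3)^{\cU}$ is Connes embeddable.

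For finite $r$, choose $\alpha>0$ with $1+2/\alpha^2=r$, and put $M=M_0^\alpha$. As $B$ is diffuse, this amplification is given by a projection in some $\Mat_k(B)$. So (a) follows from Remark~\ref{rem:corner}. Properties (b) and (c) are invariant under amplification; for (c) see \cite[Section~2.2]{HJK}.

For $r=\infty$, replace $\Omega$ by a disjoint union of countably many copies of itself. This replaces each $\pi_t^l$ by its infinite multiple, so that $M_{t_j}\cong L(\bbF_\infty)$. The proof is otherwise unchanged.
\end{proof}

\section{Applications}\label{sec:appl}

In the first three statements, $r\in(1,\infty]$ is fixed, $N=L(\bbF_r)$, and $M$ is the factor from Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:unstable}
The factor $L(\bbF_r)$ is not Ulam stable.
\end{corollary}

\begin{proof}
Suppose that it is, and let $\eps>0$ be small. Then some $\eps$-$*$-isomorphism $\varphi\colon N_{\le1}\to M_{\le1}$ is uniformly $\eps$-close to a unital $*$-homomorphism $\psi\colon N\to M^\alpha$ with $|\alpha-1|<\eps$. We argue as in \cite[Lemma~5.2]{AT}. The unit $p$ of $M$ is within $2\eps$ of the unit of $M^\alpha$. So each contraction $x\in M^\alpha$ is within $4\eps$ of $pxp$, and hence within $6\eps$ of $\psi(N)$.

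For small $\eps$ it follows that $\|E_{\psi(N)}(u)\|_2\ge\frac12$ for every unitary $u\in M^\alpha$. By Popa's intertwining theorem \cite[Theorem~2.1 and Corollary~2.3]{Pop}, a non-zero corner of $M^\alpha$ embeds into a corner of $\psi(N)\cong N$. This contradicts Theorem~\ref{thm:main}(b).
\end{proof}

\begin{corollary}\label{cor:ultra}
The factors $M$ and $L(\bbF_r)$ have isomorphic tracial reduced powers, and $M^{\cU}\cong L(\bbF_r)^{\cU}$ for every $\cU$. In particular, they are elementarily equivalent. For $r=3$ we have $h(M)=0$ and $h(M^{\cU})=\infty$.
\end{corollary}

\begin{proof}
The isomorphisms come from Lemma~\ref{lem:ultra}. For $N=L(\bbF_3)$, the properties of $1$-bounded entropy listed in \cite[Section~2.2]{HJK} give
\[
h(M^{\cU})=h(N^{\cU})\ge h(N:N^{\cU})=h(N)=\infty.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:lift}
There are $\eps_0>0$ and $\frac1k$-$*$-isomorphisms $\psi_k$ from $L(\bbF_r)$ to itself, $k\ge1$, whose uniform distance from every automorphism exceeds $\eps_0$. For every $\cU$, they induce an automorphism of $L(\bbF_r)^{\cU}$ which is not induced by any sequence of automorphisms of $L(\bbF_r)$.
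\end{corollary}

\begin{proof}
Suppose that the first assertion fails. Then $\delta$-$*$-isomorphisms of $N$ are uniformly close to automorphisms, with an error tending to $0$ with $\delta$. Choose $\delta_k$-$*$-isomorphisms $\varphi_k\colon M_{\le1}\to N_{\le1}$, and compose $\varphi_{k+1}$ with an approximate inverse of $\varphi_k$. If $\delta_k\to0$ fast enough, we obtain automorphisms $\sigma_k$ of $N$ with
\[
\sup_{x\in M_{\le1}}\|\varphi_{k+1}(x)-\sigma_k(\varphi_k(x))\|_2\le2^{-k}.
\]
The maps $(\sigma_{k-1}\cdots\sigma_1)^{-1}\circ\varphi_k$ then converge uniformly. Their limit is isometric, has dense range in $N_{\le1}$, and preserves all operations. So it extends to an isomorphism $M\cong N$, which is impossible.

For the second assertion, apply Lemma~\ref{lem:ultra} to $(\psi_k)$. Given any automorphisms $\sigma_k$, choose contractions $x_k$ with $\|\psi_k(x_k)-\sigma_k(x_k)\|_2>\eps_0$. The two induced automorphisms differ on $(x_k)$.
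\end{proof}

Finally, we show that approximate isomorphism classes can be as large as possible. The proof uses a separability argument for property (T), of the kind introduced by Connes and Popa. Let $\Gamma=\mathrm{SL}_3\bigl((\bbZ/2)[x]\bigr)$. This group has property (T), being a lattice in $\mathrm{SL}_3$ of a local field \cite{BHV}. It contains $\Lambda$ as a group of elementary matrices.

\begin{theorem}\label{thm:continuum}
There is a family of continuum many separable {\rm II}$_1$-factors, all approximately isomorphic to $L(\Gamma*\bbF_2)$, of which only countably many embed into amplifications of any given separable {\rm II}$_1$-factor. In particular, they represent continuum many stable isomorphism classes.
\end{theorem}

\begin{proof}
Partition the positive integers into consecutive blocks $I_j$ of size $\lceil e^{3^j}\rceil$, $j\ge1$. For $S\subset\bbN$ and $k\in I_j$, put $l_k=3^j$ if $j\in S$, and $l_k=3^{j+1}$ otherwise. This sequence is triadic; write $\pi^S$ for the corresponding representation $\pi_0^l$. Each $j\in S\mathbin\triangle S'$ contributes at least a fixed positive amount to the sum in Kakutani's theorem. So $\pi^S$ and $\pi^{S'}$ are disjoint if $S\mathbin\triangle S'$ is infinite. Let $S$ range over a family of continuum many sets with pairwise infinite symmetric differences.

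Induce the action on $\Omega$ from $\Lambda$ to $\Gamma$. The twisted Koopman representations of the induced action are $\operatorname{Ind}_\Lambda^\Gamma\pi_t^l$, and these are regular for $t=t_j$. Let $N_S$ be the algebra $M_0$ of the induced action. By Lemma~\ref{lem:koopman}, Theorem~\ref{thm:deformation} and Lemma~\ref{lem:ultra}, it is a II$_1$-factor approximately isomorphic to $L(\Gamma*\bbF_2)$. It contains a standard circular element $c_S$ which generates the representation $\pi^S$ under conjugation by $\Lambda$.

Suppose that uncountably many $N_S$ embed into amplifications of one separable factor. Passing to an uncountable subfamily, we find a separable II$_1$-factor $Q$, a number $\gamma>0$, and unital embeddings $\iota_S\colon N_S\to p_SQp_S$ with $\tau(p_S)\ge\gamma$. Let $(\Sigma,\kappa)$ be a Kazhdan pair for $\Gamma$ with $e\in\Sigma$. Choose $\eps>0$ with $4\eps(1+\kappa^{-1})<\gamma^{1/2}$. By separability, we may assume in addition that
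\[
\|\iota_S(\lambda_g)-\iota_{S'}(\lambda_g)\|_2\le\eps\qquad(g\in\Sigma)
\]
for all $S,S'$ in the subfamily.

Fix one member $S_0$. The group $\Gamma$ acts on $p_{S_0}L^2(Q)p_S$ by $\zeta\mapsto\iota_{S_0}(\lambda_g)\,\zeta\,\iota_S(\lambda_g)^*$, and $\Sigma$ moves $p_{S_0}p_S$ by at most $\eps$. Let $v_S$ be the projection of $p_{S_0}p_S$ onto the invariant vectors. It lies in the closed convex hull of the orbit, so it is a contraction in $Q$. It satisfies
\[
\|v_S-p_S\|_2\le\eps(1+\kappa^{-1}),\qquad \iota_{S_0}(\lambda_g)v_S=v_S\,\iota_S(\lambda_g)\quad(g\in\Gamma).
\]
Since $\|c_S\|=2$ and $\|\iota_S(c_S)\|_2\ge\gamma^{1/2}$, the element $v_S\,\iota_S(c_S)v_S^*$ is non-zero. Under conjugation by $\iota_{S_0}(\Lambda)$, it generates a representation contained in $\pi^S$. These representations are pairwise disjoint. So we have found uncountably many non-zero pairwise orthogonal vectors in $L^2(Q)$, a contradiction.
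\end{proof}

\section{Open problems}\label{sec:open}

Our deformation needs circular generators, and it leaves the subalgebra $B$ in place. It therefore says nothing about rigid factors.

\begin{openproblem}
Is a II$_1$-factor with property (T), for example $L(\mathrm{SL}_3(\bbZ))$, isomorphic to every factor which is approximately isomorphic to it? Is it Ulam stable?
\end{openproblem}

The representations $\pi_0^l$ used above are mixing, but the proof relies on their product structure.

\begin{openproblem}
Is the free Bogoljubov crossed product of every mixing orthogonal representation of $\bbZ$ on a non-zero separable Hilbert space approximately isomorphic to a free group factor?
\end{openproblem}

By Theorem~A, approximate embeddings of arbitrary accuracy can exist when there is no embedding. We do not know whether this happens for the hyperfinite target.

\begin{openproblem}
Is there, for every $\delta>0$, a $\delta$-unital $L^2$-$\delta$-$*$-homomorphism from $L(\bbF_2)$ to $\R$?
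\end{openproblem}

\end{document}
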